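# Paley graphs beyond the Weil barrier: subgraph counts, cliques and VC-dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Paley graph of order $q$ contains asymptotically the expected number of induced copies of every graph on at most $(1-\varepsilon)\log_2q$ vertices. This doubles the classical range, and the constant $1$ is optimal. In particular, the clique number is at least $(1-o(1))\log_2q$. We also show that a random induced subgraph on at most $(2-\varepsilon)\log_2q$ vertices is asymptotically uniformly distributed, and the constant $2$ is optimal. Both results come from a generic vanishing theorem for sign local systems on configuration spaces. Finally, we prove the conjecture of McDonald, Sahay and Wyman on the VC-dimension of the quadratic residues.

## 1. Introduction

Logarithms are to base $2$, $(q)_k$ denotes the falling factorial, and $\chi$ is the quadratic character of $\mathbb F_q$. For $q\equiv1\pmod4$, the Paley graph $P_q$ joins $x,y\in\mathbb F_q$ when $\chi(x-y)=1$. Up to what size do its subgraphs behave like those of a random graph?

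### Previous results

Weil's bound controls the common neighbourhood of $n$ vertices only while $2^n$ is below about $\sqrt q$. Following Graham and Spencer [GS], Bollobás and Thomason [BT] and Blass, Exoo and Harary [BEH] used it to show that $P_q$ contains every graph on $(\frac12-o(1))\log q$ vertices as an induced subgraph. Their argument also counts the copies. I know of no earlier improvement of the constant $\frac12$, even for almost all graphs.

For the existence of cliques, Ramsey theory gives more than the bound $(\frac12-o(1))\log q$ of Cohen [Co]. Arguments of Thomason and of Solymosi give $\omega(P_q)\ge(1-o(1))\log_{3.008}q$; see [KYY1]. The best bound I know that holds for all large $q$ is due to Kim, Yip and Yoo [KYY1]:
$$\omega(P_q)\ge(1-o(1))\log_{2.936}q\approx0.644\log q.$$
Upper bounds on Ramsey numbers have improved since then, with diagonal bases near $3.48$ reported in [R]. Deducing our bound directly from self-complementarity would require base $2$. For infinitely many primes, Graham and Ringrose [GR] obtained a superlogarithmic bound.

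McDonald, Sahay and Wyman [MSW] met the same barrier for VC-dimension. They proved that the translates of the squares have VC-dimension at least $(\frac12-o(1))\log q$, and conjectured that the truth is $(1+o(1))\log q$. Rodgers and Sahay [RS] proved the analogue for random sets.

### New results

Fix $\varepsilon>0$ and let $q\to\infty$.

**Theorem 1.** *Uniformly over graphs $G$ on $[n]$ with $n\le(1-\varepsilon)\log q$, the number of labelled induced copies of $G$ in $P_q$ is*
$$(1+o(1))\,q^n2^{-\binom n2}.$$
*In particular, $\omega(P_q)\ge(1-o(1))\log q$.*

Thus Paley graphs cannot give a Ramsey lower bound $R(n,n)>(2+\varepsilon)^n$ for large $n$.

**Theorem 2.** *For $n\le(2-\varepsilon)\log q$, the graph on $[n]$ induced by a uniformly random injection $[n]\to P_q$ has total variation distance $o(1)$ from $G(n,\frac12)$. In particular, almost all graphs on $[n]$ are induced subgraphs of $P_q$.*

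Both ranges are asymptotically sharp.

- If $q$ is a square, then $\mathbb F_{\sqrt q}$ is a clique. It contains $(1-o(1))q^{n/2}$ labelled copies of $K_n$, so the formula in Theorem 1 fails at $n=\lceil\log q\rceil+2$.
- For $n=\lceil2\log q\rceil+2$ we have $q^n=o(2^{\binom n2})$, so Theorem 2 fails there.

We do not determine the clique number itself, or the largest $n$ for which every $n$-vertex graph occurs.

**Theorem 3.** *Let $q$ be odd and $n\le(1-\varepsilon)\log q$. With probability $1-o(1)$, a random $n$-subset of $\mathbb F_q$ is shattered by the translates of the squares. Hence the VC-dimension of the squares is $(1+o(1))\log q$.*

### Method

Our starting point is the approach of Kim, Yip and Yoo [KYY2] to $f$-Diophantine sets. They write the indicator of a configuration as a product of factors $(1+\chi(f))/2$. They apply Weil's bound in two variables at once, so that the savings multiply. For configurations of growing size, they use the geometry of the whole configuration instead of adding one vertex at a time.

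Multiplying Weil savings gives Lemma 6 and Theorem 3 below. For Theorems 1 and 2 we replace their Lang–Weil estimate by a bound on how many terms of the expansion can lack square-root cancellation.

For a finite set $B$, let $\mathrm{Conf}(B)$ be the space of injections $B\to\mathbb C$. Given a graph $H$ on $[k]$ and $B\subseteq[k]$, let $L_B$ be the rank one local system on $\mathrm{Conf}(B)$ with the monodromy of $\prod_{ij\in H[B]}(z_i-z_j)^{1/2}$. Define the *defect*
$$d(H)=\max\{i-k:\ \mathrm H^i_c(\mathrm{Conf}([k]),L_{[k]})\ne0\},$$
with $\max\emptyset=-\infty$.

**Theorem 4.** *Uniformly for $0\le D\le k$, the number of graphs $H$ on $[k]$ with $d(H)\ge D$ is at most*
$$2^{\binom k2-Dk/2+o(k^2)}.$$

Section 2 deduces Theorems 1 and 2 from this. Sections 3–5 prove Theorem 4 by showing that a graph of large defect can be compressed. Section 6 proves Theorem 3 and is independent of the rest.

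We use Weil's bound in the following form. If $g\in\mathbb F_q[z]$ has $j$ distinct roots and is not a constant times a square, then $|\sum_z\chi(g(z))|\le(j-1)\sqrt q$.

## 2. Theorem 4 implies Theorems 1 and 2

For a graph $H$ on $[k]$, $k\ge2$, put
$$\Sigma(H)=\sum_{x:[k]\hookrightarrow\mathbb F_q}\ \prod_{ij\in H}\chi(x_i-x_j).$$

**Lemma 5.** $|\Sigma(H)|\le k!\,q^{(k+d(H))/2}$.

*Proof.* Over $\mathbb Z[1/2]$, the configuration scheme is $\mathbb A^1\times\mathbb G_m\times M_{0,k+1}$. It is the complement of a relative normal crossings divisor in the smooth proper scheme $\mathbb P^1\times\mathbb P^1\times\overline M_{0,k+1}$. The double cover $w^2=\prod_{ij\in H,\,i<j}(x_i-x_j)$ defines a tame lisse $\mathbb Q_2$-sheaf of rank one on it.

For a tame lisse sheaf on such a complement, the compactly supported Betti numbers are the same on all geometric fibres and agree with the topological ones [SGA, Th. finitude, Appendice]; compare [EVW, §7].

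Over $\mathbb C$ the space is an iterated fibre bundle whose $j$th fibre is homotopy equivalent to a wedge of $j-1$ circles. So these Betti numbers sum to at most $k!$. By Deligne [De], the Frobenius eigenvalues on $\mathrm H^i_c$ have modulus at most $q^{i/2}$. The Grothendieck–Lefschetz trace formula finishes the proof. ∎

**Lemma 6.** *If $H$ has no isolated vertices, then $|\Sigma(H)|\le(3k)^{2k}q^{15k/16}$.*

*Proof.* For disjoint vertex sets $U,W$, a vertex $v\in U$ and $y\in\mathbb F_q^W$, put
$$\phi_v(z,y)=1[z\text{ is not an entry of }y]\prod_{w\in W,\ vw\in H}\chi(z-y_w).$$

Suppose first that $H$ has a matching of size $m\ge k/4$, with sides $U,W$. Fix all other variables. The remaining sum has the form $\sum_{x,y}\alpha(x)\beta(y)\prod_{v\in U}\phi_v(x_v,y)$, where $|\alpha|,|\beta|\le1$ and $\beta$ is supported on injective tuples. By Cauchy–Schwarz its square is at most
$$q^m\sum_{y,y'\text{ injective}}\ \prod_{v\in U}\Big|\sum_z\phi_v(z,y)\phi_v(z,y')\Big|.$$
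Let $w$ be the partner of $v$. If $y'_w$ is not an entry of $y$, the inner sum is at most $2k\sqrt q$ in modulus, by Weil's bound. Otherwise it is at most $q$. So the display is at most $q^{2m}(3kq^{3/2})^m$, which gives $|\Sigma(H)|\le(3k)^kq^{k-m/4}$.

Otherwise $H$ has an independent set $U$ with $|U|>k/2$. Fix the variables $y$ on its complement $W$, and use
$$1[x\text{ injective}]=\sum_{\sigma\in\mathrm{Sym}(U)}\operatorname{sgn}(\sigma)\,1[x\circ\sigma=x].$$
For each $\sigma$, the sum over $x$ factors over the cycles. A fixed point contributes at most $2k\sqrt q$, and a longer cycle at most $q$. Hence $|\Sigma(H)|\le k!(2k)^kq^{k-|U|/2}$. ∎

*Proof of Theorems 1 and 2.* Let $p\in\{1,2\}$ and $n\le(p-\varepsilon)\log q$. Write $\tau(H)=\Sigma(H)/(q)_k$. This average is unchanged by adding isolated vertices.

Suppose $H$ has $k\le n$ vertices, none isolated. Put
$$w(H)=\max\{k-\max(d(H),0),\ k/8\}.$$
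This takes at most $k+1$ values. Lemmas 5 and 6 give $|\tau(H)|\le2(3k)^{2k}q^{-w(H)/2}$.

By Theorem 4, the number of graphs on $[k]$ with $w(H)=w$ is at most $2^{wk/2+o(k^2)}$. Since $w\ge k/8$, this is at most
$$C_\varepsilon2^{(1+\varepsilon/4)wk/2}\le C_\varepsilon q^{(p-\varepsilon/2)w/2}.$$
Summing over all graphs on $[n]$ with at least one edge, we get
$$\sum_{H\neq\emptyset}|\tau(H)|^p\le4C_\varepsilon\sum_{k=2}^n n^k(k+1)(3k)^{4k}q^{-\varepsilon k/32}=o(1).\tag{1}$$

Let $\mu(G)$ be the probability that a random injection induces $G$. Expanding the product of the factors $(1\pm\chi(x_i-x_j))/2$ gives
$$2^{\binom n2}\mu(G)=1+\sum_{H\ne\emptyset}(-1)^{|H\setminus G|}\tau(H).$$
Theorem 1 follows from (1) with $p=1$. By Parseval, the mean of $(2^{\binom n2}\mu(G)-1)^2$ over $G$ equals the sum (1) with $p=2$. Theorem 2 follows by Cauchy–Schwarz. ∎

## 3. Four topological lemmas

Fix a graph $H$ on $[k]$. Local systems are finite-dimensional over $\mathbb C$. We identify those on $\mathrm{Conf}(B)$ with representations of the pure braid group $\Gamma_B=\pi_1\mathrm{Conf}(B)$. Forgetting points gives fibre bundles, and all the spaces and fibres involved are aspherical [Bi].

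For disjoint $S,T\subseteq[k]$, let $C(S;T)$ be a fibre of $\mathrm{Conf}(S\cup T)\to\mathrm{Conf}(T)$. Thus the points of $S$ move in a plane punctured at $T$. Put
$$d(S;T)=\max\{i-|S|:\ \mathrm H_c^i(C(S;T),L_{S\cup T})\ne0\}.$$
This does not depend on the positions of the punctures, and $d(\emptyset;T)=0$.

### Splitting the defect

The first lemma is related to the bar complex filtration of Ma [Ma], which extends a vanishing theorem of Ellenberg and Shusterman. The extra feature we need is that the punctures of each piece can be prescribed in advance.

**Lemma 7.** *Suppose $d(H)$ is finite. Let $r$ be a power of two, and let $T_1,\dots,T_r\subseteq[k]$ be disjoint with union $Z$. Then there are disjoint sets $S_1,\dots,S_r\subseteq[k]\setminus Z$, each of size at most $k/r$, such that*
$$\sum_jd(S_j;T_j)\ge d(H)-|Z|-r.$$

*Proof.* The Leray spectral sequence over $\mathrm{Conf}(Z)$, which has real dimension $2|Z|$, gives $d([k]\setminus Z;Z)\ge d(H)-|Z|$.

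It therefore suffices to iterate the following claim. If $T=T'\sqcup T''$, then there are disjoint $S',S''\subseteq S$, each of size at most $|S|/2$, with
$$d(S;T)\le1+d(S';T')+d(S'';T'').\tag{2}$$

We may assume $S\neq\emptyset$. Define a continuous map $f:\mathbb C\to[-\pi/2,\pi/2]$ by $f(\sin(\alpha+i\beta))=\alpha$ for $|\alpha|\le\pi/2$ and $\beta\in\mathbb R$. Its extreme level sets are the rays $(-\infty,-1]$ and $[1,\infty)$. Every other level set is a properly embedded line. The nonempty regions $\{f<\theta\}$ and $\{f>\theta\}$ are homeomorphic to planes. Place $T'$ on the first ray and $T''$ on the second.

For $z\in C(S;T)$, let $\theta$ be the $(\lfloor|S|/2\rfloor+1)$th smallest of the values $f(z_i)$, $i\in S$, counted with multiplicity. Partition $S=S'\sqcup S^0\sqcup S''$ according as $f(z_i)$ is less than, equal to, or greater than $\theta$. Then $|S'|,|S''|\le|S|/2$.

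Stratify $C(S;T)$ by this partition, by whether $\theta$ is $-\pi/2$, interior or $\pi/2$, and by which point of $S^0$, if any, lies at $\pm1$. Under passage to a limit $S^0$ can only grow, and if it does not grow the partition is unchanged. So the strata can be ordered with all initial unions closed.

Each stratum is a finite disjoint union of products
$$(\text{open cell})\times C(S';T')\times C(S'';T'').$$
The cell records $\theta$ and the positions of $S^0$ on the level set, so its dimension is at most $|S^0|+1$. The product structure over interior values of $\theta$ comes from piecewise linear reparametrisation of $\alpha$.

On such a product the local system is $L_{S'\cup T'}\boxtimes L_{S''\cup T''}$, because a point moving in a simply connected region does not wind around points outside it. By Künneth, the compactly supported cohomology of the stratum vanishes in degrees above $|S|+1+d(S';T')+d(S'';T'')$. The long exact sequences of the stratification now give (2). ∎

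### Chains

For $B'\subseteq B$, confine the points of $B'$ to a disc and fix the other points outside it. This gives an inclusion $\Gamma_{B'}\to\Gamma_B$, well defined up to conjugacy. Write $W|_{B'}$ for the resulting restriction of a representation $W$. Restriction is transitive up to isomorphism, and $L_B|_{B'}=L_{B'}$.

For $x\notin B$ we have $\Gamma_{B\cup x}=F_x\rtimes\Gamma_B$, where $F_x$ is the free group of rank $|B|$ in which only $x$ moves. For a representation $W$ of $\Gamma_{B\cup x}$, define a representation of $\Gamma_B$ by
$$\partial_xW=\mathrm H_1(F_x,W)\oplus W|_B.$$
Its dimension is at most $(|B|+1)\dim W$. Call its composition factors the *children* of $W$. By the long exact homology sequence, every child of $W$ is a child of some composition factor of $W$.

Let $X=(x_1,\dots,x_h)$ be a sequence of distinct vertices, and let $Y$ be a set disjoint from it. Put $B_j=\{x_j,\dots,x_h\}\cup Y$. A *chain for $(X,Y)$* is a sequence $W_1,\dots,W_{h+1}$ in which $W_1=L_{B_1}$ and $W_{j+1}$ is a composition factor of $\partial_{x_j}W_j$. Call $x_j$ *null* if $F_{x_j}$ acts trivially on $W_j$.

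**Lemma 8.** *For every ordering $X$ of $S$, some chain for $(X,T)$ has at least $d(S;T)$ null vertices.*

*Proof.* We may assume that $d=d(S;T)$ is finite. Put $G_j=\ker(\Gamma_{B_j}\to\Gamma_T)$. By Poincaré duality, $\mathrm H_{h-d}(G_1,W_1)\ne0$.

Suppose $W_j$ is irreducible and $\mathrm H_i(G_j,W_j)\neq0$. By Hochschild–Serre, one of
$$\mathrm H_i(G_{j+1},\mathrm H_0(F_{x_j},W_j)),\qquad \mathrm H_{i-1}(G_{j+1},\mathrm H_1(F_{x_j},W_j))$$
is nonzero. In the first case the coinvariants form a nonzero quotient of the irreducible representation $W_j$. So $x_j$ is null, and the coinvariants are $W_j|_{B_{j+1}}$.

In either case, let $W_{j+1}$ be a composition factor of the coefficient module for which the same homology group is nonzero. Since $G_{h+1}$ is trivial, the final degree is zero. So the second case was used $h-d$ times and the first case $d$ times. ∎

**Lemma 9.** *Given a chain for $(X,Y)$, an initial segment $X'$ of $X$, and $Y'\subseteq Y$, there is a chain for $(X',Y')$ in which every null vertex lying in $X'$ remains null.*

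*Proof.* We first show that, for $B'\subseteq B$,
$$\text{every composition factor of }(\partial_xW)|_{B'}\text{ is a child of }W|_{B'\cup x}.\tag{3}$$
Number the strands with $B\setminus B'$ first, then $B'$, then $x$. The standard generators $A_{ix}$ give a free product decomposition $F_x=F'*F''$, according as $i\in B'$ or $i\notin B'$. The group $\Gamma_{B'}$ normalises $F'$. It centralises $F''$, since $A_{ix}$ commutes with $A_{vw}$ whenever $i<v<w<x$.

Thus the Mayer–Vietoris sequence
$$0\to\mathrm H_1(F',W)\oplus\mathrm H_1(F'',W)\to\mathrm H_1(F_x,W)\to W$$
is $\Gamma_{B'}$-equivariant. Moreover $\mathrm H_1(F'',W)$ embeds equivariantly in a direct sum of copies of $W|_{B'}$. This proves (3).

Now let $X'=(x_1,\dots,x_g)$ and $B_j'=\{x_j,\dots,x_g\}\cup Y'$. Choose any composition factor $W'_{g+1}$ of $W_{g+1}|_{B'_{g+1}}$. Working backwards, (3) lets us choose a composition factor $W'_j$ of $W_j|_{B'_j}$ having $W'_{j+1}$ as a child. This is a chain, since $W_1'=L_{B'_1}$. Triviality of the action of $F_{x_j}$ passes to restrictions and their composition factors. ∎

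The *row* of $x_j$ is the list of adjacencies between $x_j$ and $B_{j+1}$. The next lemma says that null rows can be recovered from the other rows and a short label.

**Lemma 10.** *Fix $X,Y$ and put $n=h+|Y|$. One can assign to every pair consisting of a graph and a chain for $(X,Y)$ a label in $[n^h]$, so that the label, the set of null vertices and the non-null rows together determine all the rows.*

*Proof.* Let $\ell_j$ be the sign character of $\Gamma_{B_j}$ given by the edges in the row of $x_j$. Write $W_j=V_j\otimes L_{B_j}$. The operation $\partial_{x_j}$ commutes with twisting by characters pulled back from $\Gamma_{B_{j+1}}$. So $V_1$ is trivial and $V_{j+1}$ is a child of $V_j\otimes\ell_j$.

For each isomorphism class $U$ of irreducible representations of $\Gamma_{B_j}$, fix, independently of the graph, an injection
$$\iota_U:\{(V,i):V\text{ a child of }U,\ i\in[n^{h-j}\dim V]\}\longrightarrow[n^{h-j+1}\dim U].$$
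Here children are taken up to isomorphism. The injection exists because $\dim\partial_{x_j}U\le n\dim U$. Set $i_{h+1}=1$ and $i_j=\iota_{V_j\otimes\ell_j}(V_{j+1},i_{j+1})$. The label is $i_1$.

To decode, suppose $V_j$ and $i_j$ are known. If $x_j$ is not null, its row is given. If $x_j$ is null, then $F_{x_j}$ acts on $V_j$ by the character $\ell_j$, and the values of this character on the standard generators give the row. In both cases we know $V_j\otimes\ell_j$, and inverting its injection recovers $V_{j+1}$ and $i_{j+1}$. ∎

## 4. Finding compressible rectangles

In Sections 4 and 5, $k\to\infty$, and all estimates are uniform in $H$ and $D$. Put $\lambda=\lceil(\log k)^{1/4}\rceil$. Choose a power of two $r$ such that $s=k/r$ lies in $[\lambda^{20},2\lambda^{20})$, and set
$$t=\lambda^{19},\quad a=\lambda^{17},\quad u=\lambda^{12},\quad\Lambda=2^\lambda,\quad m=\lceil s/a\rceil,\quad\gamma=\frac1{rm}.$$
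Note that $\gamma k=s/m\sim a$.

For disjoint $K,Y\subseteq[k]$ and any $R\subseteq[k]$, consider all chains for $(X,Y)$ in which $X$ consists of at most $s$ elements of $(K\cup R)\setminus Y$. Let $\nu_R(K,Y)$ be the largest number of null vertices lying in $K$ in such a chain. It is increasing in $R$ and at most $|K|$.

By Lemma 10, once we know the adjacencies inside $K$ and those meeting $R$, a short label saves $|Y|\nu_R(K,Y)$ bits in describing the rectangle $K\times Y$. We now find many such rectangles, evenly spread and sharing one small set $R$.

**Proposition 11.** *Suppose $d(H)\ge D\ge0$. There are a set $R$ with $|R|\le2k/\lambda$ and a random pair $(\mathbf K,\mathbf Y)$ of disjoint sets, with $|\mathbf K|\le s$ and $|\mathbf Y|=u$, such that:*

1. $\mathbb E\,\nu_R(\mathbf K,\mathbf Y)\ge\gamma(D-o(k))$.
2. *For every $B\subseteq[k]^2$,*
$$\mathbb E\,|B\cap(\mathbf K\times\mathbf Y)|\le\frac{\gamma u}{k}\big(|B|+o(k^2)\big).$$
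3. *With $Q_K=\{y:\Pr(y\in\mathbf Y\mid\mathbf K=K)>k^{-1/2}\}$,*
$$\mathbb E\big(|\mathbf K|\,|\mathbf Y\cap Q_{\mathbf K}|\big)=o(\gamma uk).$$

Step 3 of the proof uses the spread approximation procedure of Kupavskii and Zakharov [KZ]. Step 5 is a simple second-moment form of the spread lemma of [ALWZ]; compare [MNSZ].

*Proof.* **Step 1: a random small piece.** Choose disjoint $t$-sets $T_1,\dots,T_r$ uniformly at random. Apply Lemma 7, and let $(S,T)=(S_j,T_j)$ for a uniformly random $j$. Then $T$ is a uniform $t$-set, and
$$|S|\le s,\qquad\Pr(x\in S)\le1/r\ \ \text{for all }x,\qquad\mathbb E\,d(S;T)\ge D/r-o(s).\tag{4}$$
Given $(S,T)$, let $\mathbf Y$ be a uniform $u$-subset of $T$.

Write $\pi(B)=\Pr(B\subseteq S)$. Then $\sum_{|B|=j}\pi(B)\le s^j$ and $\sum_B\pi(B)\le2^s$.

**Step 2: partitioning the piece.** Put $A_0=S$ and proceed for $i=1,\dots,m$. If $|A_{i-1}|<a$, put $K_i=\emptyset$. Otherwise let $K_i$ maximise $\pi(K)\Lambda^{2|K|}$ among subsets $K\subseteq A_{i-1}$ with $|K|\ge a$, breaking ties by a fixed rule. Put $A_i=A_{i-1}\setminus K_i$.

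Then $|A_m|<a$. When $K_i\neq\emptyset$, maximality gives
$$\pi(K_i\cup B)\le\Lambda^{-2|B|}\pi(K_i)\qquad(B\subseteq A_i).\tag{5}$$
Let $\mathbf K=K_{\mathbf i}$, where $\mathbf i$ is uniform in $[m]$ and independent of everything else.

**Step 3: making the remainders spread.** Fix $i$, a nonempty set $K$ and a set $Y$ such that the event $\Omega=\{K_i=K,\ \mathbf Y=Y\}$ has positive probability. We partition $\Omega$ into *cells* and define $J_i\subseteq A_i$ on each.

Start with $\Omega'=\Omega$. While $\Pr(\Omega')>\Pr(\Omega)/s$, choose $J$ maximising
$$\Lambda^{|J|}\Pr(\Omega'\cap\{J\subseteq A_i\}).$$
Declare $\Omega'\cap\{J\subseteq A_i\}$ a cell, set $J_i=J$ on it, and remove it from $\Omega'$. What remains at the end is the *last cell*, on which we set $J_i=A_i$. When $K_i=\emptyset$, set $J_i=\emptyset$.

By maximality, every cell $\mathcal C$ of positive probability satisfies
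$$\Pr(B\subseteq A_i\setminus J_i\mid\mathcal C)\le\Lambda^{-|B|}\qquad\text{for all }B.\tag{6}$$

We claim that $J^*=\bigcup_iJ_i$ satisfies
$$\mathbb E|J^*|=o(s).\tag{7}$$
For a cell other than the last, comparison with $J=\emptyset$ and then (5) give
$$\Lambda^{-|J|}\Pr(\Omega)/s\le\Pr(\mathcal C)\le\pi(K\cup J)\le\Lambda^{-2|J|}\pi(K).$$
Call $\Omega$ *rare* if $\Pr(\Omega)<\pi(K)k^{-u}s^{-|K|-3}$. Summing over $i,K,Y$, the rare events have total probability at most $m/s^2$. The last cells have total probability at most $m/s$. Outside these events,
$$\lambda|J_i|\le u\log k+(|K_i|+4)\log s$$
for every nonempty $K_i$. Since $|K_i|\ge\lambda^{17}$, $u\log k\le\lambda^{16}$ and $\log s=o(\lambda)$, this gives $|J_i|=o(|K_i|)$. So (7) holds.

**Step 4: null vertices.** Order $S$ by listing
$$A_m\setminus J^*,\quad K_m\setminus J^*,\quad\dots,\quad K_1\setminus J^*,\quad J^*.$$
By Lemma 8, some chain for this ordering and $T$ has at least $d(S;T)$ null vertices. For each $i$, apply Lemma 9 to the initial segment $(A_i\cup K_i)\setminus J^*$ and to $\mathbf Y\subseteq T$. This gives
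$$\sum_{i=1}^m\nu_{A_i\setminus J_i}(K_i,\mathbf Y)\ge d(S;T)-a-|J^*|.\tag{8}$$

**Step 5: one set $R$ for all pieces.** Let $\mathbf R$ contain each vertex independently with probability $1/\lambda$, independently of all previous choices. Condition on a cell, which fixes $K_i$ and $\mathbf Y$. Write $A=A_i\setminus J_i$, and let $A'$ be an independent copy of $A$.

The law of $\mathbf R\cup A$ has density $\varphi(R)=\mathbb E_A\big(\lambda^{|A|}1[A\subseteq R]\big)$ with respect to the law of $\mathbf R$. By (6),
$$\mathbb E\,\varphi(\mathbf R)^2=\mathbb E\,\lambda^{|A\cap A'|}\le\mathbb E\sum_{B\subseteq A}(\lambda/\Lambda)^{|B|}\le(1+\lambda/\Lambda)^s=1+o(1).$$
So the two laws have total variation distance $o(1)$. By monotonicity of $\nu$, on each cell we therefore have
$$\mathbb E\,\nu_{\mathbf R}(K_i,\mathbf Y)\ge\mathbb E\,\nu_A(K_i,\mathbf Y)-o(|K_i|).$$
Together with (4), (7) and (8), this yields
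$$\mathbb E\sum_i\nu_{\mathbf R}(K_i,\mathbf Y)\ge D/r-o(s).$$
The sum is always at most $s$, and $\Pr(|\mathbf R|>2k/\lambda)=o(1)$. So some fixed $R$ with $|R|\le2k/\lambda$ satisfies the same estimate. Dividing by $m$ proves part 1.

**Step 6: part 2.** Put $B_x=\{y:(x,y)\in B\}$. Hoeffding's inequality for sampling without replacement gives
$$\Pr\big(|T\cap B_x|>t|B_x|/k+t/\lambda\big)\le e^{-2t/\lambda^2}\le k^{-2}.$$
Hence, by (4),
$$\mathbb E|B\cap(\mathbf K\times\mathbf Y)|\le\frac u{mt}\sum_x\mathbb E\big(1[x\in S]\,|T\cap B_x|\big)\le\frac um\sum_x\Big(\frac{|B_x|}{rk}+\frac1{r\lambda}+\frac1{k^2}\Big),$$
which is the required bound.

**Step 7: part 3.** With probability at least $1-k^{-a}$, every $a$-subset $B$ of $S$ has $\pi(B)\ge k^{-2a}$. In that case every nonempty $K_i$ has $\pi(K_i)\ge k^{-2a}\Lambda^{-2s}$, by its choice. The number of sets $K$ satisfying this inequality is at most
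$$2^sk^{2a}\Lambda^{2s}=2^{O(\lambda^{21})}.$$
For each fixed $K$ we have $|Q_K|\le u\sqrt k$, so
$$\Pr(|T\cap Q_K|\ge t/\lambda)\le2^t(u/\sqrt k)^{t/\lambda}=2^{-(1/2+o(1))\lambda^{22}}.$$
By a union bound, with probability $1-O(1/k)$ either $\mathbf K=\emptyset$ or $|T\cap Q_{\mathbf K}|\le t/\lambda$. Given $(S,T,\mathbf i)$, the set $\mathbf Y$ is uniform in $T$. Also $\mathbb E|\mathbf K|\le\gamma k$. So the expectation in part 3 is at most $\gamma uk/\lambda+O(su/k)=o(\gamma uk)$. ∎

## 5. Proof of Theorem 4

### An almost uniform covering

Fix $H$ with $d(H)\ge D$ and apply Proposition 11. Put $b=\lambda^{20}$ and $N=\lfloor\lambda k/(b\gamma u)\rfloor$.

Perform $N$ independent rounds. In each round, sample $\mathbf K$ and then $b$ conditionally independent copies of $\mathbf Y$ given $\mathbf K$. This produces $M=Nb$ rectangles $K^j\times Y^j$, where
$$M\gamma u/k=(1-o(1))\lambda,\qquad M\gamma u/k\le\lambda,\qquad M=O(k^2\lambda^{-28}),\qquad Ns^2=o(k^2).\tag{9}$$

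Let $c(x,y)$ count the rectangles containing $(x,y)$. We claim that
$$\mathbb E\sum_{x,y}(c(x,y)-\lambda)_+=o(\lambda k^2).\tag{10}$$
Write $c=c'+c''$, where $c''(x,y)$ counts those rectangles for which $y\in Q_{K^j}$. Then
$$(c-\lambda)_+\le c''+(\mathbb Ec-\lambda)_++|c'-\mathbb Ec'|.$$
By part 3 of the proposition, $\mathbb E\sum c''=o(\lambda k^2)$. Part 2 with $B=\{\mathbb Ec>\lambda\}$ gives $\sum(\mathbb Ec-\lambda)_+=o(\lambda k^2)$.

Given $\mathbf K$, the contribution of one round to $c'(x,y)$ is binomial with mean at most $bk^{-1/2}\le1$. Its second moment is therefore at most twice its mean. The rounds are independent, so $\operatorname{Var}c'\le2\mathbb Ec$. By Cauchy–Schwarz,
$$\sum_{x,y}\mathbb E|c'-\mathbb Ec'|\le\sum_{x,y}\sqrt{2\mathbb Ec}=O(\sqrt\lambda\,k^2).$$
This proves (10).

Put $\nu_j=\nu_R(K^j,Y^j)$. By part 1, (9) and (10), some outcome satisfies
$$\sum_{j=1}^Mu\nu_j-\sum_{x,y}(c(x,y)-\lambda)_+\ge\lambda\big(Dk-o(k^2)\big).\tag{11}$$
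Fix such an outcome for each $H$.

### Certificates

The *certificate* of $H$ records:

- the set $R$ and the $M$ rectangles;
- the adjacency of every pair that meets $R$ or lies inside some $K^j$;
- for each rectangle, the sequence $X$, the null set and the label of a chain attaining $\nu_j$.

There are at most $N$ distinct sets $K^j$. So by (9), a certificate can be written in
$$O(k+|R|k+Ns^2+Ms\log k)=o(k^2)$$
bits. It remains to bound the size of a class $\mathcal F$ of graphs sharing one certificate.

Consider the $j$th rectangle and its sequence $X\subseteq K^j\cup R$. The certificate determines all adjacencies inside $X$, and all those between $X\setminus K^j$ and $Y^j$. By Lemma 10, the adjacencies from the $\nu_j$ null vertices of $K^j$ to $Y^j$ are then determined by the rest of the rectangle. Hence the graphs in $\mathcal F$ have at most $2^{(|K^j|-\nu_j)u}$ different restrictions to $K^j\times Y^j$.

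### Entropy

We finish with the argument behind Shearer's inequality [CGFS]. Choose a graph uniformly from $\mathcal F$, and let $\xi_e$ indicate whether the pair $e$ is an edge. Order the pairs arbitrarily and put
$$\kappa(e)=1-\mathrm{Ent}(\xi_e\mid\xi_{e'}:e'<e)\in[0,1],$$
where $\mathrm{Ent}$ is Shannon entropy. The chain rule gives $\log|\mathcal F|=\binom k2-\sum_e\kappa(e)$.

Conditioning reduces entropy, so for each $j$,
$$\sum_{x\in K^j,\,y\in Y^j}(1-\kappa(xy))\le\mathrm{Ent}(\xi_{xy}:x\in K^j,\ y\in Y^j)\le(|K^j|-\nu_j)u.$$
Sum over $j$. Each unordered pair corresponds to two ordered pairs, so
$$\sum_ju\nu_j\le\sum_{x\ne y}c(x,y)\kappa(xy)\le2\lambda\sum_e\kappa(e)+\sum_{x,y}(c(x,y)-\lambda)_+.$$
By (11), $\sum_e\kappa(e)\ge Dk/2-o(k^2)$. Thus $|\mathcal F|\le2^{\binom k2-Dk/2+o(k^2)}$. Multiplying by the $2^{o(k^2)}$ possible certificates proves Theorem 4, and with it Theorems 1 and 2. ∎

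## 6. Proof of Theorem 3

Choose $y_1,\dots,y_n\in\mathbb F_q$ independently and uniformly. For $\sigma\in\{\pm1\}^n$, let
$$N_\sigma=\#\{x\in\mathbb F_q:\chi(y_i-x)=\sigma_i\text{ for all }i\},\qquad\mu=q2^{-n}\ge q^\varepsilon.$$

Fix $j\geq1$. For a tuple $\mathbf x=(x_1,\dots,x_j)$ of distinct elements, define $\delta_\pm(\mathbf x)$ by
$$\Pr_y\big(\chi(y-x_1)=\dots=\chi(y-x_j)=\pm1\big)=2^{-j}(1+\delta_\pm(\mathbf x)).$$
Expanding in characters and applying Weil's bound gives $\delta_\pm=O_j(q^{-1/2})$. The average of the left side over $\mathbf x$ is exactly $(\frac{q-1}2)_j/(q)_j$, so $\mathbb E_{\mathbf x}\delta_\pm=O_j(1/q)$.

In the product below, the linear terms therefore contribute $O_j(n/q)$, and every higher term contains at least two Weil savings:
$$\mathbb E\,(N_\sigma)_j=(q)_j2^{-jn}\,\mathbb E_{\mathbf x}\prod_{i=1}^n(1+\delta_{\sigma_i}(\mathbf x))=\mu^j\big(1+O_j(n^2/q)\big).\tag{12}$$

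Fix an integer $h\ge1/\varepsilon$. Write $(z-\mu)^{2h}=\sum_{j=0}^{2h}c_j\,(z)_j$, where $c_j=O_h(\mu^{2h-j})$. A Poisson variable of mean $\mu$ has factorial moments $\mu^j$, and its central moment of order $2h$ is $O_h(\mu^h)$. So (12) gives
$$\mathbb E(N_\sigma-\mu)^{2h}=O_h(\mu^h+\mu^{2h}n^2/q).$$
By Markov's inequality,
$$\Pr(N_\sigma=0)=O_h(\mu^{-h}+n^2/q)=O_\varepsilon(n^2/q).$$

A union bound over the $2^n\le q^{1-\varepsilon}$ patterns shows that all of them occur with probability $1-O_\varepsilon(n^2q^{-\varepsilon})$. In that case the $y_i$ are distinct and form a shattered set. Conditioned on being distinct, they form a uniform $n$-subset, which proves the first assertion.

There are only $q$ translates, so no set of more than $\log q$ elements is shattered. This proves the second assertion. ∎
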